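\documentclass[10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\sym}[1]{\mathcal S^{#1}}
\newcommand{\psd}[1]{\mathcal S^{#1}_+}
\newcommand{\Diag}{\operatorname{Diag}}

\title{Exponential lower bounds for semidefinite feasibility\\ and weak infeasibility in arithmetic models of computing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the real number model of computing, feasibility of a semidefinite program (SDP) is in NP and in co-NP, and it is a long-standing question whether it is in P. We prove that it is not, provided that any one of the following holds: the $\tau$-conjecture of Shub and Smale, their hypothesis on factorials, or the nonuniform average-case hardness of factoring. With no hypothesis at all, we prove that SDP feasibility has no strongly polynomial algorithm that works by arithmetic operations and comparisons on the entries of the data. For $m\le n^2$ constraints on matrices of order $n$ our bound is $(2n^2/m)^{\Omega(m)}$. When $m\le n^{2-\delta}$, this matches the 1997 upper bound of Porkolab and Khachiyan up to a constant factor in the exponent. An exponential bound also holds for algorithms that extract exact roots of polynomials, when the data are algebraic numbers and size is measured by height. All our results apply as well to recognizing weakly infeasible SDPs and bad projections of the psd cone.
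\end{abstract}

\section{Introduction}

We study how many arithmetic operations are needed to decide whether the system
\begin{equation}\label{p}\tag{P}
\A X=b,\qquad X\in\psd n
\end{equation}
has a solution. Here $\psd n$ is the cone of positive semidefinite (psd) matrices of order $n$. The data are $b\in\R^m$ and symmetric matrices $A_1,\dots,A_m$, which define $\A X=(A_1\bullet X,\dots,A_m\bullet X)^\top$, where $A\bullet X$ is the trace of $AX$.

Ramana \cite{Ramana} proved that this problem is in NP and in co-NP in the real number model of Blum, Shub, and Smale \cite{BSS}. Pataki and Touzov \cite{PT} found a transparent certificate for its most delicate outcome, weak infeasibility. They record as open whether the status of \eqref{p} can be decided in polynomial time in this model \cite[Remark 2]{PT}. A small example suggests why the answer should be no.

\begin{example}\label{ex-sqrt}
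Given $x_1,\dots,x_q\ge0$ and a real $t$, consider the classical system \cite{Goemans}
\begin{equation}\label{sqrt}
\begin{pmatrix}1&y_j\\ y_j&x_j\end{pmatrix}\succeq0\quad(j=1,\dots,q),\qquad y_1+\dots+y_q\ge t .
\end{equation}
It is feasible exactly when $t\le\sqrt{x_1}+\dots+\sqrt{x_q}$. An algorithm that uses arithmetic operations and comparisons can only notice this boundary by testing a rational function that vanishes on it. Such a function cannot distinguish a square root from its negative, so it vanishes on all $2^q$ sheets
\[
t=\pm\sqrt{x_1}\pm\dots\pm\sqrt{x_q}.
\]
When $x_j=4^{j-1}$, these values of $t$ are all the odd integers between $-2^q$ and $2^q$. Thus a fast algorithm for a convex problem appears to give a short program for a polynomial with exponentially many integer roots. Such programs are believed not to exist.
\end{example}

Much is known about the complexity of \eqref{p}:
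\begin{itemize}
\item Porkolab and Khachiyan \cite{PK} decide feasibility with $mn^{O(\min\{m,n^2\})}$ arithmetic operations. On integer data of $L$ bits their numbers have $Ln^{O(\min\{m,n^2\})}$ bits.
\item For linear programming, a 2026 preprint of OpenAI reports a strongly polynomial algorithm, which extends to a single second order cone constraint. Elder \cite[Section 3.1]{Elder} describes these results and notes that they do not cover \eqref{sqrt}.
\item If the number of operations may grow with the length of integer data, then \eqref{sqrt} can be decided with polynomially many of them, as Tiwari showed \cite{Tiwari}.
\item In the Turing model, SDP feasibility is at least as hard as comparing integers given by arithmetic circuits \cite{TV} and as solving simple stochastic games \cite{BLS}. A recent preprint places it in the counting hierarchy \cite{Meiburg}.
\end{itemize}
To our knowledge, no superpolynomial lower bound in the real number model has been derived from a standard hypothesis, and strongly polynomial algorithms have not been ruled out. The familiar SDPs with huge or irrational solutions do not rule them out, since a decision algorithm need not write down a solution. NP-hardness is not a promising route either, because of Ramana's theorem.

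Our contributions are three lower bounds. Theorem \ref{thm-real} answers the question above in the negative, under any one of three well known hypotheses. An unconditional negative answer would separate P from NP over the reals. Theorem \ref{thm-strong} is unconditional: it rules out strongly polynomial algorithms, and shows that the bound of Porkolab and Khachiyan is close to optimal. Since \eqref{sqrt} is trivial for an algorithm that can take square roots, one may hope that root extraction restores strong polynomiality. Theorem \ref{thm-roots} shows that it does not. None of these theorems bounds the running time of a Turing machine; Section \ref{sec-discussion} lists the models that remain open.

We build on several earlier ideas:
\begin{itemize}
\item An algorithm must test a multiple of the polynomial that defines the boundary of the set it decides. This is a standard principle, used for example in \cite{Cucker,CSS}.
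\item Shub and Smale \cite{SS} connected such multiples to factorials for machines over the \emph{complex} numbers; see also \cite{Malajovich}. Their hard problem, membership in $\{1,\dots,k\}$, is solved over the reals by binary search. In our instances the hard set consists of conjugates of a single threshold, so comparisons do not avoid it. The link from integer roots to factoring is due to Lipton \cite{Lipton}.
\item Hypersurfaces of high degree attached to SDPs were studied by Nie, Ranestad, and Sturmfels \cite{NRS}, and by Jiang and Sturmfels \cite{JS}. To turn degree into bit size we use the determinant method of Bombieri and Pila \cite{BP}.
\end{itemize}

Section \ref{sec-prelim} fixes the models of computing. Section \ref{sec-main} states the results and reduces all our decision problems to one. Section \ref{sec-construct} constructs hard instances, and Sections \ref{sec-real}--\ref{sec-roots} prove the three theorems.

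\section{Preliminaries}\label{sec-prelim}

\paragraph{Matrices and infeasibility}
We write $\sym n$ for the symmetric matrices of order $n$ and $\oplus$ for the block diagonal sum. The notation $X\succeq0$ ($X\succ0$) says that $X$ is psd (positive definite). An infeasible system \eqref{p} is \emph{weakly infeasible} if $b$ lies in the closure of $\A\psd n$, and \emph{strongly infeasible} otherwise. The map $\A$ is a \emph{bad projection} if $\A\psd n$ is not closed \cite{JS,PT}.

Logarithms have base $2$. We often use the Schwartz--Zippel lemma: a nonzero polynomial of degree $e$ vanishes on at most an $e/H$ fraction of the grid $\{1,\dots,H\}^N$.

\paragraph{Computation trees}
A \emph{computation tree} is a finite rooted tree. An inner node either applies one of $+,-,\times,/$ to inputs, constants, or earlier results, or branches three ways on the sign of such a number. The leaves carry answers. No admissible input may cause a division by zero.

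A machine in the real number model \cite{BSS} is a finite program made of such steps, with finitely many real constants. On inputs of a fixed dimension, a machine that halts within $T$ steps unrolls into a tree of depth $O(T)$.

\paragraph{Sizes and strong polynomiality}
The \emph{size} of a fraction $u/v$ in lowest terms is $1+\log\max\{|u|,|v|\}$.

\begin{definition}\label{def-bounded}
Let $K,c\ge1$. A tree with rational constants is \emph{$(K,c)$-bounded} on a set of inputs if the following holds for every $L$. Whenever all entries of an input in the set have size at most $L$, every number used in its run has size at most $KL^c$.
\end{definition}

Following Tardos \cite{Tardos}, an algorithm is \emph{strongly polynomial} if it consists of arithmetic operations and comparisons, their number is polynomial in the dimensions, and on rational data all numbers have polynomial size. For each $n$ and $m$ it gives a $(K,c)$-bounded tree of depth $T$, where $c$ is fixed and $T,K$ are polynomial in $n$ and $m$. In this definition an entry of the data is a single number. A variant supplies its numerator and denominator separately; see \cite[Section 1.1]{DKNOV}.

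\paragraph{Roots and heights}
An \emph{extended tree} has real algebraic inputs and constants, and one more kind of node. Given earlier numbers $c_0,\dots,c_{d-1}$, such a node returns the $i$th smallest real root of $w^d+c_{d-1}w^{d-1}+\dots+c_0$. The integers $i$ and $d$ are fixed in the node, the root must exist, and the node counts as $d$ steps. So extended trees can compute square roots and eigenvalues.

The size of an algebraic number $\alpha$ is $1+h(\alpha)$, where $h$ is the absolute logarithmic Weil height. This agrees with the size of a fraction, and we use Definition \ref{def-bounded} for extended trees as well. Recall that
\[
h(\alpha)=\sum_v n_v\log\max\{1,|\alpha|_v\},
\]
where $v$ runs over the places of a number field $\mathbb K\ni\alpha$ and $n_v=[\mathbb K_v:\Q_v]/[\mathbb K:\Q]$. We need three standard facts \cite[Chapter 1]{BG}. First, $h(\alpha^r)=|r|h(\alpha)$ for rational $r$, and $h(\alpha\beta)\le h(\alpha)+h(\beta)$. Second, if $f$ is an integer polynomial of degree $e$ whose coefficients have absolute values summing to $S\ge1$, then $h(f(\alpha_1,\alpha_2,\dots))\le\log S+e\sum_ih(\alpha_i)$. Third, every complex root of the monic polynomial above has height at most $1+\sum_i h(c_i)$.

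\paragraph{Three hypotheses}
For an integer polynomial $f$, let $\tau(f)$ be the least number of additions, subtractions, and multiplications that produce $f$ from $1$ and the variables. We have $\deg f\le2^{\tau(f)}$, and $\tau(a)\le2\log a$ for a positive integer $a$.
\begin{itemize}
\item The \emph{$\tau$-conjecture} \cite{SS}, which is Smale's fourth problem \cite{Smale}: a nonzero $f\in\Z[t]$ has at most $(1+\tau(f))^{O(1)}$ distinct integer roots.
\item The \emph{factorial hypothesis} \cite{SS}: there is no sequence of nonzero integers $a_k$ such that $\tau(a_k\,k!)\le(\log k)^{O(1)}$.
\item The \emph{factoring hypothesis}: for every family of polynomial size Boolean circuits and all large $i$, the circuits factor the product of two independent uniform primes below $2^i$ with probability less than $1/4$.
\end{itemize}

\section{The main results, and an easy reduction}\label{sec-main}

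We consider four questions about instances with $m$ constraints and matrices of order $n\ge2$.
\begin{itemize}
\item[(Q1)] Is \eqref{p} feasible?
\item[(Q2)] Given that \eqref{p} is not strongly infeasible, is it feasible or weakly infeasible?
\item[(Q3)] Given that \eqref{p} is infeasible, is it weakly or strongly infeasible?
\item[(Q4)] Is $\A$ a bad projection?
\end{itemize}

\begin{theorem}\label{thm-real}
Suppose a machine in the real number model answers one of (Q1)--(Q4) within $T=T(n,m)$ steps.
\begin{enumerate}
\item If the factorial hypothesis or the factoring hypothesis holds, then $T$ is not bounded by a polynomial.
\item If the $\tau$-conjecture holds, then there is $\epsilon>0$ such that
\[
\max\{T,n\}\ge(2n/m)^{\epsilon m}\qquad\text{whenever } 1\le m\le n.
\]
\end{enumerate}
Both statements remain true if the machine may guess bits nondeterministically, or toss coins and err with probability at most $1/3$.
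\end{theorem}

Together with Ramana's theorem, this gives a separation of complexity classes.

\begin{corollary}
Under any one of the three hypotheses, SDP feasibility lies in $\mathrm{NP}_\R\cap\mathrm{coNP}_\R$ but not in $\mathrm P_\R$.
\end{corollary}

The next two theorems need no hypothesis.

\begin{theorem}\label{thm-strong}
For every $c\ge1$ there is $\epsilon>0$ such that the following holds whenever $1\le m\le n^2$.
\begin{enumerate}
\item If a tree of depth $T$ answers one of (Q1)--(Q4) on rational instances and is $(K,c)$-bounded on them, then
\[
\max\{T,K,n\}\ge(2n^2/m)^{\epsilon m}.
\]
In particular, none of the four questions has a strongly polynomial algorithm.
\item If a tree of any depth answers one of (Q1)--(Q4) on integer instances and is $(K,1)$-bounded on them, then $\max\{K,n\}\ge(2n^2/m)^{\epsilon m}$.
\end{enumerate}
\end{theorem}

The bound is $n^{\Omega(m)}$ when $m\le n^{2-\delta}$ for a fixed $\delta>0$, and it is $2^{\Omega(n^2)}$ when $m=n^2$. Part 2 is the setting of \cite{PK}. It also covers algorithms that see numerators and denominators separately, as long as their numbers grow linearly in $L$.

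\begin{theorem}\label{thm-roots}
For every $c\ge1$ there is $\epsilon>0$ with the following property. If an extended tree of depth $T$ answers one of (Q1)--(Q4) on real algebraic instances and is $(K,c)$-bounded on them, then $\max\{T,K,2\}\ge2^{\epsilon\min\{m,n\}}$.
\end{theorem}

To treat the four questions at once, we define two disjoint sets of tuples $M=(M_1,\dots,M_\mu)$ of matrices in $\sym\nu$:
\begin{align*}
\PP&=\{M:\text{ some }Y\succ0\text{ satisfies }M_i\bullet Y=0\text{ for all }i\},\\
\DD&=\{M:\text{ some linear combination of the }M_i\text{ is positive definite}\}.
\end{align*}
By the separation theorem, $M\in\PP$ exactly when the span of the $M_i$ contains no nonzero psd matrix.

\begin{lemma}\label{lem-reduce}
Suppose $n\ge\nu+2$ and $m\ge\mu+3$, and fix one of (Q1)--(Q4). We can map every tuple $M$ to an admissible instance so that all tuples in $\PP$ get one answer and all tuples in $\DD$ get the other. Each entry of the instance is a fixed entry of $M$ or one of the constants $0,\pm1$.
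\end{lemma}

\begin{proof}
Adding zero rows and columns to the $A_i$, or adding equations $0=0$, changes none of the answers. So it suffices to use order $\nu+2$ and at most $\mu+3$ constraints. For $\eta>0$ let
\[
E_1=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
E_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
W_\eta=\begin{pmatrix}\eta&1/2\\1/2&1/(4\eta)\end{pmatrix}\succeq0.
\]
If $W\succeq0$ and $E_1\bullet W=0$, then $E_2\bullet W=0$. On the other hand, $E_1\bullet W_\eta=\eta$ and $E_2\bullet W_\eta=1$. This is the minimal weakly infeasible system of \cite[Example 1]{PT}.

Each instance below includes the constraints $(M_i\oplus0)\bullet X=0$ for all $i$. If $M\in\DD$, these force the leading $\nu\times\nu$ block of a psd $X$ to be zero. If $M\in\PP$, we fix $Y$ as in the definition, with trace $1$.

For (Q1) and (Q2) we add $(0\oplus E_1)\bullet X=0$ and $(I\oplus E_2)\bullet X=1$. The matrices $0\oplus W_\eta$ show that this system is never strongly infeasible. It has the solution $Y\oplus0$ if $M\in\PP$, and it is infeasible if $M\in\DD$.

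For (Q3) we add $(I\oplus0)\bullet X=1$, $(0\oplus E_1)\bullet X=0$, and $(0\oplus E_2)\bullet X=1$. This system is always infeasible. If $M\in\PP$, the matrices $Y\oplus W_\eta$ show that it is weakly infeasible. If $M\in\DD$, we choose $y$ with $\sum y_iM_i\succeq I$. Then a combination of the constraints has a psd matrix on the left and $-1$ on the right, so the system is strongly infeasible.

For (Q4) we let $\A$ consist of the $M_i\oplus0$, followed by $(-I)\oplus E_1$ and $0\oplus E_2$. If $M\in\PP$, the positive definite matrix $Y\oplus I$ is in the nullspace of $\A$. Hence $\A\psd{\nu+2}$ is the range of $\A$, which is closed. If $M\in\DD$, then $(0,\dots,0,1)^\top$ is the limit of $\A(0\oplus W_\eta)$ but is not in $\A\psd{\nu+2}$.
\end{proof}

So in all three theorems we may assume that the algorithm runs on tuples and tells $\PP$ from $\DD$.

\section{How to construct hard instances}\label{sec-construct}

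We describe two families of tuples on the common boundary of $\PP$ and $\DD$. Polynomials that vanish on the first have many linear factors after a change of variables. Polynomials that vanish on the second have very large degree.

\paragraph{Sums of eigenvalues}
This family generalizes Example \ref{ex-sqrt}. Given $B_1,C_1,\dots,B_q,C_q\in\sym d$ and $t\in\R$, let $M(B,C,t)$ be the tuple of coefficient matrices of $y_0,\dots,y_q$ in
\begin{equation}\label{pencil}
(y_1B_1-y_0C_1)\oplus\dots\oplus(y_qB_q-y_0C_q)\oplus(y_0t-y_1-\dots-y_q)\oplus(y_0).
\end{equation}
Here $\nu=qd+2$ and $\mu=q+1$. Suppose all $B_j$ are positive definite, and let $\lambda_j$ be the least $\lambda$ with $\lambda B_j\succeq C_j$. Then
\begin{equation}\label{threshold}
M(B,C,t)\in\DD\ \text{ if } t>\textstyle\sum_j\lambda_j,\qquad
M(B,C,t)\in\PP\ \text{ if } t<\sum_j\lambda_j .
\end{equation}
For the first claim, take $y_0=1$ and $y_j$ slightly above $\lambda_j$. For the second, suppose \eqref{pencil} is psd. Then $y_0\ge0$, $y_j\ge y_0\lambda_j$, and $y_0t\ge\sum_{j\ge1} y_j$. These inequalities force $y_0=0$, and then $y=0$.

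Next we introduce $d\times d$ matrices of variables $G_j$ and vectors of variables $a_j=(a_{j1},\dots,a_{jd})$. For a polynomial $F(B,C,t)$, let $\widehat F(G,a,t)$ be the result of substituting
\[
B_j=G_j^\top G_j,\qquad C_j=G_j^\top\Diag(a_j)G_j .
\]
For $\sigma\in\{1,\dots,d\}^q$ we set $\ell_\sigma=a_{1\sigma(1)}+\dots+a_{q\sigma(q)}$.

\begin{lemma}\label{lem-split}
Let $\FF$ be a finite set of nonzero real polynomials in $(B,C,t)$. Suppose that every point with all $B_j\succ0$ and $t=\sum_j\lambda_j$ is a zero of some member of $\FF$. Then there is $F\in\FF$ such that $\widehat F$ is nonzero and $\widehat F(G,a,\ell_\sigma)$ is identically zero for every $\sigma$.
\end{lemma}

\begin{proof}
If $G_j$ is invertible and $a_{j1}$ is the largest entry of $a_j$, then $\lambda_j=a_{j1}$. So the polynomial $\prod_{F\in\FF}\widehat F(G,a,\sum_ja_{j1})$ vanishes on a nonempty open set. Hence one of its factors is identically zero, and we fix the corresponding $F$.

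Applying one permutation to both the rows of $G_j$ and the entries of $a_j$ changes neither $B_j$ nor $C_j$. So it leaves $\widehat F$ unchanged, and we obtain $\widehat F(G,a,\ell_\sigma)=0$ for every $\sigma$. Finally, by simultaneous diagonalization the substitution reaches every $(B,C)$ with all $B_j\succ0$. These points form an open set, so $\widehat F\ne0$.
\end{proof}

\paragraph{Subspaces that touch the psd cone}
As in the constructions of \cite{PT}, we start from a tuple whose status is evident, then apply row operations and a congruence. Let $1\le k<\nu$ and $\mu=k(k+1)/2$. Choose a $\nu\times\nu$ matrix $G$, numbers $y_2,\dots,y_\mu$, and matrices $R_2,\dots,R_\mu\in\sym\nu$, in each of which the last $k$ diagonal entries sum to zero. Set
\begin{equation}\label{phi}
M_j=G^\top R_jG\quad(j\ge2),\qquad M_1=G^\top(I_{\nu-k}\oplus0)G+\sum_{j\ge2}y_jM_j .
\end{equation}
After eliminating the last diagonal entry of each $R_j$, we get a polynomial map $\varphi$ from a parameter space $\R^p$ to the space $\R^N$ of tuples. It has integer coefficients and degree at most $4$.

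\begin{lemma}\label{lem-degree}
The map $\varphi$ has the following properties.
\begin{enumerate}
\item Every point of $\varphi(\R^p)$ is a limit of interior points of $\PP$, and also of interior points of $\DD$.
\item If $U$ is a nonzero polynomial and $U\circ\varphi=0$, then $\deg U\ge(\nu/4k)^\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For item 1 we may assume that $G$ is invertible, by continuity. Adding $\eta I$ to $M_1$, with $\eta>0$, gives a point of the open set $\DD$.

The nonzero psd matrix $Y_0=G^{-1}(0\oplus I_k)G^{-\top}$ is orthogonal to all $M_j$. We project the $M_j$ onto the hyperplane orthogonal to $Y=Y_0+\eta I$. This hyperplane has dimension at least $\mu$, so a small perturbation within it makes them linearly independent. The resulting tuple is interior to $\PP$, since near it the projection of $Y$ onto the orthogonal complement of the span varies continuously. Letting $\eta$ and the perturbation tend to zero proves item 1.

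For item 2, let $\mathcal V$ be the cone of complex symmetric matrices of order $\nu$ and rank at most $\nu-k$. It is irreducible of codimension $\mu$, and by Harris and Tu \cite{HT} its degree is
\[
\delta=\prod_{i=0}^{k-1}\binom{\nu+i}{k-i}\Big/\binom{2i+1}{i}
\ \ge\ \prod_{i=0}^{k-1}\frac{(\nu/k)^{k-i}}{4^i}\ \ge\ \Bigl(\frac{\nu}{4k}\Bigr)^{\mu}.
\]
The identity $U\circ\varphi=0$ also holds for complex parameters. We claim that
\begin{equation}\label{join}
U\Bigl(Z+\sum_{j\ge2}y_jM_j,\,M_2,\dots,M_\mu\Bigr)=0
\end{equation}
for all $Z\in\mathcal V$, all $y$, and all complex symmetric $M_2,\dots,M_\mu$.

By continuity we may assume that $Z=G_0^\top(I_{\nu-k}\oplus0)G_0$ with $G_0$ invertible, and that the $M_j$ are generic. Then the trailing $k\times k$ blocks of the $\mu-1$ matrices $G_0^{-\top}M_jG_0^{-1}$ span a generic hyperplane of complex symmetric matrices. Its normal under the trace form is nonsingular, so it equals $WW^\top$ for an invertible complex $W$. Let $G=(I\oplus W^{-1})G_0$. Then $G^\top(I_{\nu-k}\oplus0)G=Z$, and the trailing block of $R_j=G^{-\top}M_jG^{-1}$ has trace zero. So the argument of $U$ in \eqref{join} has the form \eqref{phi}, which proves the claim.

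Now fix generic $M_2,\dots,M_\mu$, so that $U$ remains a nonzero polynomial in its first argument. Projection from their span maps the projective variety of $\mathcal V$ birationally onto a hypersurface of degree $\delta$ \cite[Lecture 18]{Harris}. That is, the sum of $\mathcal V$ and this span is an irreducible hypersurface of degree $\delta$. By \eqref{join} our polynomial vanishes on it, so $\deg U\ge\delta$.
\end{proof}

\section{Proof of Theorem \ref{thm-real}}\label{sec-real}

We first extract from the machine a short program with no branching, division, or real constants. In this section the implied constants depend only on the machine.

\begin{lemma}\label{lem-program}
Let $n\ge qd+4$ and $q+4\le m\le n$. There is a nonzero integer polynomial $\Gamma$ in $t$, the $a_{ji}$, and $O(n^2)$ other variables, such that $\tau(\Gamma)=O(T+n^3)$ and $t-\ell_\sigma$ divides $\Gamma$ over $\Z$ for every $\sigma$.
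\end{lemma}

\begin{proof}
The constants of the machine generate a field $\Q(\theta)(\omega)$, where the finite tuple $\theta$ is algebraically independent and $\omega$ is algebraic of some degree $e$ over $\Q(\theta)$. After scaling $\omega$, its monic minimal polynomial has coefficients in $\Z[\theta]$. So $\mathcal O=\Z[\theta][\omega]$ is a free $\Z[\theta]$-module with basis $1,\omega,\dots,\omega^{e-1}$. We write each constant as a quotient of two elements of $\mathcal O$.

We run the machine on the instances that Lemma \ref{lem-reduce} builds from $M(B,C,t)$, and unroll it into a tree. We store each number as a numerator and a denominator in $\mathcal O[B,C,t]$, without cancelling. An arithmetic step costs at most four ring operations. By induction, a denominator is nonzero at every input that reaches its node. Hence the sign of a tested number is the sign of the product of its numerator and denominator.

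Let $\FF$ be the set of these products that are not identically zero. If the machine guesses bits or tosses coins, we take the union over the finitely many bit strings. Near a point where no member of $\FF$ vanishes, all paths are constant, and so is the answer. By \eqref{threshold}, the set $\FF$ therefore satisfies the assumption of Lemma \ref{lem-split}. Let $F$ be the polynomial given by that lemma.

We can compute $\widehat F$ from the variables and a fixed finite subset of $\mathcal O$ by $O(T+n^3)$ ring operations. Write $\widehat F=\sum_{i<e}\Gamma_i\,\omega^i$ with $\Gamma_i\in\Z[\theta,G,a,t]$, and regard $\theta$ as a tuple of variables. A ring operation amounts to $O(1)$ operations on such coordinates, so $\tau(\Gamma_i)=O(T+n^3)$. Each $\Gamma_i$ vanishes when $t=\ell_\sigma$, because the powers of $\omega$ form a basis. Hence each is divisible by $t-\ell_\sigma$, which is monic in $t$. Any nonzero $\Gamma_i$ can serve as $\Gamma$.
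\end{proof}

The values suggested in Example \ref{ex-sqrt} might make $\Gamma$ vanish identically in $t$, so we choose values from a large grid instead. Below we write $s=\tau(\Gamma)$.

\begin{proof}[Proof of part 2]
For $m<16$ the bound follows from $\max\{T,n\}\ge n$, if $\epsilon$ is small. Otherwise let $q=\lfloor m/8\rfloor\ge m/16$ and $d=\lfloor(n-4)/q\rfloor\ge2n/m$, and apply Lemma \ref{lem-program}.

The nonzero polynomial $\Gamma\cdot\prod_{\sigma\ne\sigma'}(\ell_\sigma-\ell_{\sigma'})$ has degree at most $2^s+d^{2q}\le2^s+4^n$. So it is nonzero at a point whose coordinates are positive integers of size $O(s+n)$. We substitute these integers for all variables of $\Gamma$ except $t$. The result is a nonzero $f\in\Z[t]$ with at least $d^q$ distinct integer roots, and
\[
\tau(f)=O(n^2(s+n))=O((T+n)^5).
\]
The $\tau$-conjecture now gives $(2n/m)^{m/16}\le d^q\le\max\{T,n\}^{O(1)}$.
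\end{proof}

\begin{proof}[Proof of part 1]
We assume that $T$ is bounded by a polynomial and refute both hypotheses. Given a large integer $k$, apply Lemma \ref{lem-program} with
\[
d=2,\qquad q=\lceil2\log k\rceil+2,\qquad n=2q+4,\qquad m=q+4 .
\]
Then $s\le(\log k)^{O(1)}$. Draw all variables of $\Gamma$ independently and uniformly from $\{1,\dots,H\}$, where $H=4\cdot2^s+4(2q+1)k^2$. The value of $\Gamma$ is zero with probability at most $1/4$.

Fix a prime $p\le k$, and suppose first that $t$ and the $a_{ji}$ are exactly uniform modulo $p$. Any two of the $2^q$ forms $t-\ell_\sigma$ are linearly independent modulo $p$, so their values are uniform and pairwise independent. The number of forms that vanish has mean $2^q/p$, and its variance is at most its mean. By Chebyshev's inequality, none vanishes with probability at most $p/2^q$. The true distribution of these $2q+1$ residues is within total variation distance $(2q+1)p/H$ of uniform.

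Summing over $p$, we see that with probability at least
\[
1-\frac14-\frac{k^2}{2^q}-\frac{(2q+1)k^2}{H}\ \ge\ \frac14
\]
the value of $\Gamma$ is nonzero and divisible by every prime $p\le k$. Let $W_k$ be such a value. Then $\tau(W_k)\le s+O(n^2\log H)\le(\log k)^{O(1)}$. Every prime occurs in $k!$ with exponent less than $k$, so squaring $W_k$ a total of $\lceil\log k\rceil$ times gives a nonzero multiple of $k!$. Thus the factorial hypothesis fails.

For factoring we argue in the spirit of \cite{Lipton}. Let $k=2^j$ with $j$ large, and let $\rho(i)$ be the fraction of the primes below $2^i$ that divide $W_k$. Then $\rho(j)=1$, and $\rho(i)\to0$ as $i\to\infty$. Take the least $i>j$ with $\rho(i)\le1/2$. By the prime number theorem, at least $2/5$ of the primes below $2^i$ are below $2^{i-1}$, so $\rho(i)\ge1/5$.

Hence, of two random primes below $2^i$, exactly one divides $W_k$ with probability $2\rho(i)(1-\rho(i))>1/4$. In that case we factor their product by running the program for $W_k$ modulo the product and taking a greatest common divisor. Since $j<i$, this is a Boolean circuit of size polynomial in $i$. We obtain such circuits for infinitely many $i$, so the factoring hypothesis fails as well.
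\end{proof}

\section{Proof of Theorem \ref{thm-strong}}\label{sec-strong}

For $m<256$ both bounds hold if $\epsilon$ is small, since the maxima are at least $n$. For $m\ge256$ we use the map $\varphi$ with $\nu=n-2$ and $k=\lfloor\sqrt m/16\rfloor$. Then $m/2048\le\mu\le m-3$ and $\nu/4k\ge2n/\sqrt m$. So Lemma \ref{lem-reduce} applies, and the degree bound of Lemma \ref{lem-degree} is
\begin{equation}\label{D}
D:=(\nu/4k)^\mu\ \ge\ (2n^2/m)^{m/4096}.
\end{equation}
We delete the nodes that no rational input reaches (in part 2, no integer input). Each remaining inner node computes or tests a rational function of the tuple $z\in\R^N$. We write it as $U/V$ with coprime $U,V\in\Q[z]$.

A function of degree $D$ has large values when $L\to\infty$, but for $c>1$ these are within the budget $KL^c$. So for part 1 we must detect large degree at inputs whose size is far below $D$. The next lemma does this, by the determinant method of \cite{BP}.

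\begin{lemma}\label{lem-det}
Let $g=u/v$, where $u,v\in\Q[x]$ are coprime and have degree at most $e$. Suppose that $g$ has no pole in the closed complex unit disk and that $|g|\le1$ there. Let $B,H$ be positive integers with $H>4B^2$ and $H\ge e+B$. If $g(i/H^3)$ has denominator at most $2^B$ for $i=1,\dots,H$, then $\deg u<B$.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_{2B}$ be the functions $x^j$ and $x^jg(x)$ for $0\le j<B$. Choose any $2B$ of the points $i/H^3$, call them $\xi_1,\dots,\xi_{2B}$, and set $\Delta(w)=\det(f_j(w\xi_i))_{i,j}$.

On the disk $|w|\le H^2$ the function $\Delta$ is holomorphic and bounded by $(2B)!$. Row $i$ of the matrix has the form $\sum_l(w\xi_i)^l\gamma_l$, with vectors $\gamma_l$ that do not depend on $i$. When we expand the determinant by rows, only choices of distinct indices $l$ contribute. So $\Delta$ vanishes at $0$ to order at least $B(2B-1)$, and the Schwarz lemma gives
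\[
|\Delta(1)|\le(2B)!\,H^{-2B(2B-1)}.
\]
Now multiply the columns of $x^j$ and $x^jg$ by $H^{3j}$, and row $i$ by the denominator of $g(\xi_i)$. This turns $\Delta(1)$ into an integer of absolute value at most
\[
(2B)!\,H^{-2B(2B-1)}\,H^{3B(B-1)}\,2^{2B^2}\ \le\ (4B^2/H)^B\,(4/H)^{B^2}\ <\ 1 .
\]
Hence $\Delta(1)=0$ for every choice of the points. So there are polynomials $u_1,v_1$ of degree less than $B$, not both zero, such that $u_1=v_1g$ at all $H$ points. The polynomial $u_1v-v_1u$ has degree less than $H$, so it is zero. Thus $v_1\ne0$ and $g=u_1/v_1$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of part 1]
Let $s=\lceil C\max\{T,K,n\}\rceil$ and $H=2^s$. Here $C$ is a large constant that depends only on $c$, and the implied constants below do not depend on $C$. The tree has at most $3^{T+1}$ nodes, and all $U$ and $V$ have degree at most $2^T$.

\emph{Step 1: a short boundary point.} The product of all those $U\circ\varphi$ that are not identically zero has degree at most $4\cdot2^T3^{T+1}<H$. So there is $z_0\in\varphi(\{1,\dots,H\}^p)$ such that, at every node,
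\begin{equation}\label{generic}
U(z_0)=0\quad\Longrightarrow\quad U\circ\varphi=0 .
\end{equation}
The entries of $z_0$ are integers of size $O(s)$.

On the path of $z_0$ some tested function is not identically zero but vanishes at $z_0$. Otherwise all nearby rational inputs would follow the same path, contrary to item 1 of Lemma \ref{lem-degree}. Let $F=U/V$ be the first such function. By \eqref{generic} and item 2 of that lemma,
\begin{equation}\label{degU}
\deg U\ge D .
\end{equation}
Also $V(z_0)\ne0$, since $F$ is computed at $z_0$ without dividing by zero.

\emph{Step 2: the run is stable.} All numbers in the run on $z_0$ have size at most some integer $B_0\le s^{O(1)}$. With $\beta=2^{B_0}\ge2$, the nonzero ones have absolute value between $1/\beta$ and $\beta$.

Suppose we perturb the operands of one step by complex numbers of modulus at most $\eta\le1/(2\beta)$. A sum or difference moves by at most $2\eta$, a product by at most $3\beta\eta$, and a quotient by at most $4\beta^3\eta$. All three bounds are at most $\beta^5\eta$.

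Let $r=\beta^{-5T-2}$, and perform the arithmetic of this path at a complex $z$ with $\|z-z_0\|_\infty\le r$. By induction, no division by zero occurs, and every number moves by at most $\beta^{-2}\le1/(2\beta)$. In particular, $F$ is holomorphic and $|F|\le1$ on this polydisk. Each test before that of $F$ concerns a function that is identically zero or keeps its sign at real points of the polydisk. So every rational point of the polydisk reaches the test of $F$.

\emph{Step 3: restriction to a line.} Consider $U(z_0+xv)$ and $V(z_0+xv)$ as polynomials in $x$, for a direction $v$. The common complex zeros of $U$ and $V$ have codimension at least two and do not include $z_0$, so a generic line through $z_0$ misses them. Hence the product of the resultant and the two leading coefficients is a nonzero polynomial in $v$. Its degree is at most $2\cdot4^T+2\cdot2^T<H$, so it is nonzero at some $v\in\{1,\dots,H\}^N$. Define
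\[
g(x)=F\bigl(z_0+(r/H)\,x\,v\bigr).
\]
In lowest terms, the numerator of $g$ has degree $\deg U$. By Step 2, on the closed unit disk $g$ has no pole and $|g|\le1$.

For $i=1,\dots,H$, the entries of $z_0+(ri/H^4)v$ have size $O(TB_0+s)\le s^{O(1)}$. By Step 2 the tree computes $g(i/H^3)$ on this input. So these values have size at most some integer $B\le s^{O(1)}$. If $C$ is large enough, then $H=2^s$ exceeds both $4B^2$ and $2^T+B$. Lemma \ref{lem-det} and \eqref{degU} give
\[
D\le\deg U<B\le s^{O(1)},
\]
and the result follows from \eqref{D}.
\end{proof}

\begin{example}[Example \ref{ex-sqrt} continued]
The same proof applies to \eqref{sqrt}, with the map $\varphi(a)=(a_1^4,\dots,a_q^4,\sum_ja_j^2)$. A nonzero polynomial that vanishes on its image vanishes on all $2^q$ sheets, so it has degree at least $2^q$. Thus even this second order cone system has no strongly polynomial algorithm.
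\end{example}

Part 2 is simpler, because we can let $L$ tend to infinity. The argument resembles the degree bounds in Koiran's weak model \cite{CSS}.

\begin{proof}[Proof of part 2]
Write $U^*$ for the homogeneous part of top degree of $U$. Call a rational point $z$ \emph{general} if $U^*(z)V^*(z)\ne0$ for every nonzero function $U/V$ of the tree.

Let $z$ be a general integer point and $z'$ any integer point. For large integers $\lambda$, the sign of $U/V$ at $z'+\lambda z$ is that of $U^*(z)V^*(z)$. So these inputs follow a path $\pi(z)$ that does not depend on $z'$. The path is unchanged by positive scaling of $z$, so it is defined for all general points.

Let $U/V$ be a nonzero function tested on $\pi(z)$. Choose $z'$ so that the complex line $z'+\C z$ misses the common zeros of $U$ and $V$. On this line $U$ and $V$ restrict to coprime polynomials in $\lambda$ of full degree. After we clear the denominators of their coefficients, the greatest common divisor of their values at integers is bounded. So the value of $U/V$ has size $\max\{\deg U,\deg V\}\log\lambda+O(1)$, while the entries of the input have size at most $\log\lambda+O(1)$. It follows that $\deg U\le K$ and $\deg V\le K$.

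Suppose $K<D$. By item 2 of Lemma \ref{lem-degree}, there is $z_0\in\varphi(\R^p)$ with $U^*(z_0)V^*(z_0)\ne0$ for every nonzero function tested on any path $\pi(z)$. Then all general points near $z_0$ have the same path, since there is no node at which two such paths could first part. By item 1 of that lemma, these points include members of both $\PP$ and $\DD$. Both sets are invariant under positive scaling, so the tree errs on some integer input. Hence $K\ge D$.
\end{proof}

\section{Proof of Theorem \ref{thm-roots}}\label{sec-roots}

Degree alone is no obstacle once roots are allowed, as Example \ref{ex-sqrt} shows. We prove instead that a bounded extended tree forces the normal vector of the boundary to have small height. We may assume $T\ge2$ and $\min\{m,n\}\ge8$. Let $q=\lfloor\min\{m,n\}/8\rfloor$ and $D=2^q$.

\emph{Step 1: the instances.} Given $z=(z_1,z_2)$, take variables $y_0$ and $y_{ij}$ for $i=1,2$ and $j=1,\dots,q$, and abbreviate $y_{i0}=z_iy_0$. Our tuple consists of the coefficient matrices of
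\[
(y_0-y_{1q}-y_{2q})\ \oplus\ \bigoplus_{i,j}\begin{pmatrix}y_0&y_{i,j-1}\\ y_{i,j-1}&y_{ij}\end{pmatrix}.
\]
Here $\nu=4q+1$ and $\mu=2q+1$, so Lemma \ref{lem-reduce} applies. Let $f(z)=z_1^D+z_2^D-1$. If $f(z)<0$, the tuple is in $\DD$: take $y_0=1$ and each $y_{ij}$ slightly above $y_{i,j-1}^2$. If $f(z)>0$, it is in $\PP$. Indeed, a psd combination with $y_0=1$ would have $y_{iq}\ge z_i^D$, which is impossible, and a psd combination with $y_0=0$ is zero.

For a positive integer $l$ let $\kappa=2^{1+1/l}$, and consider the point
\begin{equation}\label{points}
z_0=(1+\kappa^D)^{-1/D}\,(\kappa,1)
\end{equation}
on the curve $f=0$. We have $1\le h(\kappa)\le2$, so both coordinates have size at most $6$. Hence all numbers in the run on $z_0$ have size at most $B=6^cK$.

\emph{Step 2: a power series that vanishes at $z_0$.} We follow the path of $z_0$ and maintain two properties. All real algebraic inputs near $z_0$ have followed the same path so far, and each number they have computed is given by a convergent power series at $z_0$.

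An arithmetic node preserves both properties. So does a test, unless the tested series is nonzero and vanishes at $z_0$. In that case we stop and call the series $F$.

Consider a root node with polynomial $g(z,w)$. For each complex root $\omega$ of $g(z_0,\cdot)$, of multiplicity $j_\omega$, the implicit function theorem gives a series $w_\omega(z)$ with value $\omega$ at $z_0$ that solves $\partial_w^{j_\omega-1}g=0$. The series $\partial_w^ig(z,w_\omega(z))$ with $0\le i<j_\omega-1$ all vanish at $z_0$. If one of them is nonzero, we stop and call it $F$. Otherwise $g=\prod_\omega(w-w_\omega(z))^{j_\omega}$. For real $z$ near $z_0$ the real roots then stay real and keep their order, and the others stay nonreal. So the node returns one fixed series $w_\omega$, and we continue.

We must stop before reaching a leaf, since both answers occur near $z_0$. Thus we obtain a nonzero series $F$ with $F(z_0)=0$.

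Let $x(z)$ be the vector of the series computed on the way, together with $w_\omega$ and $F$ if we stopped at a root node. It has at most $T+2$ entries, one of which is $F$. It solves a system $\Phi(z,x)=0$ with one equation for each entry $x_i$. This equation has one of the forms
\[
x_i=u\pm v,\qquad x_i=uv,\qquad vx_i=u,\qquad \partial_w^{j_\omega-1}g(x_i)=0,\qquad x_i=\partial_w^{j}g(u),
\]
where $u$, $v$, and the coefficients of $g$ are inputs, constants, or earlier entries. The Jacobian $J$ of $\Phi$ with respect to $x$ at $(z_0,x(z_0))$ is triangular with nonzero diagonal.

\emph{Step 3: the choice of $z_0$.} Only finitely many systems $\Phi$ can arise from the tree. Each has finitely many solutions with nonzero divisors $v$ in an algebraic closure of $\C(z)$. So, whatever $z_0$ is, $F$ satisfies one of finitely many irreducible polynomial equations
\[
\Psi_0(z)+\Psi_1(z)F+\Psi_2(z)F^2+\dots=0 .
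\]
Here $\Psi_0\ne0$ because $F\ne0$, and $\Psi_0$ vanishes wherever $F$ does.

The union of the complex curves $\Psi_0=0$ and $f=0$ has finitely many singular points, and there are infinitely many points \eqref{points}. We choose $z_0$ to be nonsingular. Then the complex zeros of $F$ near $z_0$ lie on the smooth curve $f=0$. Hence $F$ equals $f^e$ times a series that is nonzero at $z_0$, for some $e\ge1$.

Write $Z=z-z_0$. The part of $F$ of lowest degree is a nonzero multiple of $(\kappa^{D-1}Z_1+Z_2)^e$. So the coefficients $F_{e0}$ of $Z_1^e$ and $F_{0e}$ of $Z_2^e$ satisfy
\begin{equation}\label{normal}
h(F_{e0}/F_{0e})=e(D-1)\,h(\kappa)\ \ge\ e(D-1).
\end{equation}

\emph{Step 4: the coefficients are small.} This step is a quantitative form of Eisenstein's theorem on algebraic power series. The vector $Y=x(z)-x(z_0)$ satisfies
\[
Y=\Theta(Z,Y),\qquad\text{where}\quad\Theta(Z,Y):=Y-J^{-1}\Phi(z_0+Z,\,x(z_0)+Y).
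\]
Every monomial of $\Theta$ contains a variable of $Z$ or has degree at least two in $Y$. Hence the iteration $Y\mapsto\Theta(Z,Y)$, started at $0$, fixes at least one more degree of our series in each round.

Each equation in $\Phi$ has $O(T)$ terms. Each term has degree $O(T)$, involves at most two variables, and has an integer factor of absolute value at most $T!$. So $\Theta$ has at most $S=T^{O(1)}$ terms in total. The entries of $x(z_0)$ are numbers of the run, a root $\omega$, or $0$, so they have height at most $TB+1$. By Cramer's rule, each coefficient of $\Theta$ is a quotient of two integer polynomials in these entries, the coordinates of $z_0$, and $O(T)$ constants of the run. These polynomials have degree $T^{O(1)}$, and their coefficients have absolute values summing to at most $2^{T^{O(1)}}$. Thus each coefficient of $\Theta$ has height at most $T^{O(1)}B$.

Take a number field that contains the coefficients of $\Theta$, and hence those of $F$. For each place $v$, let $\beta_v$ be the maximum of $1$ and the $v$-adic absolute values of the coefficients of $\Theta$. Put $\rho_v=1/\beta_v$ if $v$ is finite, and $\rho_v=1/(S\beta_v)$ if $v$ is infinite. Then
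\[
\Lambda:=\sum_vn_v\log(1/\rho_v)\ \le\ T^{O(1)}B .
\]
Give a polynomial $\sum_\alpha c_\alpha Z^\alpha$ the submultiplicative norm $\sum_\alpha|c_\alpha|_v\,\rho_v^{2|\alpha|}$, with the sum replaced by a maximum if $v$ is finite. If all entries of $Y$ have norm at most $\rho_v$, then every monomial of $\Theta$ has norm at most $\rho_v^2$. So all entries of $\Theta(Z,Y)$ again have norm at most $\rho_v$.

It follows that $|F_\alpha|_v\le\rho_v^{-2|\alpha|}$ for all $\alpha$ and $v$. In particular, $F_{e0}$ and $F_{0e}$ have height at most $2e\Lambda$. When we compare with \eqref{normal}, the multiplicity $e$ cancels:
\[
2^q-1\ \le\ 4\Lambda\ \le\ T^{O(1)}\,6^cK .
\]
This proves the theorem. \qed

\section{Discussion and conclusion}\label{sec-discussion}

We showed that the algebraic boundary between feasible and infeasible SDPs obstructs efficient exact algorithms in three arithmetic models. The instances for part 1 of Theorem \ref{thm-real} and for Theorem \ref{thm-roots} have diagonal blocks of order at most two, so these results already hold for second order cone programs.

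Theorem \ref{thm-real} also tells us something about certificates. The status of a linear program is certified by a basis, which is a string of bits. The certificate of weak infeasibility in \cite{PT} has a combinatorial part, the block structure of the echelon form, and a numerical part, which consists of real matrices. Since Theorem \ref{thm-real} allows the machine to guess bits, under any of our hypotheses the numerical part is essential. No certificate made only of bits can be checked in polynomial time.

Several questions remain open, and our proofs do not settle them.
\begin{itemize}
\item Is SDP feasibility in P in the Turing model? Our bounds concern algorithms whose number of operations is bounded in terms of $n$ and $m$ alone, and which have no rounding operation.
\item Does Theorem \ref{thm-real} hold for machines that extract roots at unit cost, with no limit on the size of their numbers? Theorem \ref{thm-roots} needs such a limit, and it needs it on algebraic as well as rational data.
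\item Does part 1 of Theorem \ref{thm-strong} hold for algorithms that run only on integer data, or that receive numerators and denominators separately? Part 2 answers this when sizes grow linearly in $L$.
\end{itemize}

\end{document}
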